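\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{conj}[prop]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A nearly optimal prime geodesic theorem]{Transfer operators twisted by length gradients, and a nearly optimal prime geodesic theorem for random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
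We prove that, for every $\eps>0$, a Weil--Petersson random closed hyperbolic surface of genus $g$ satisfies the prime geodesic theorem with error term $O(X^{1/2+\eps})$, with probability tending to $1$ as $g\to\infty$. Here the surface is fixed and $X$ tends to infinity. The exponent $1/2$ cannot be lowered, and the best exponent previously known for non-arithmetic surfaces is the classical $3/4$. The proof establishes nearly square-root cancellation in the traces of a transfer operator twisted by the gradient of the length on Teichm\"uller space.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $Y$ be a closed oriented hyperbolic surface of genus $g\ge2$. The nontrivial zeros of its Selberg zeta function
\[
 Z(s)=\prod_{\gamma\ \mathrm{primitive}}\ \prod_{k=0}^\infty\big(1-e^{-(s+k)\ell(\gamma)}\big)
\]
are the points $s$ for which $s(1-s)$ is a Laplace eigenvalue of $Y$. Hence only finitely many of them, say $1=s_0>s_1\ge s_2\ge\dots$, lie to the right of the line $\Rea s=\frac12$. The prime geodesic theorem concerns the difference
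\[
 E_Y(X)=\Psi_Y(X)-\sum_{s_j>1/2}\frac{X^{s_j}}{s_j},
 \qquad\text{where}\quad
 \Psi_Y(X)=\sum_{e^{\ell(\gamma)}\le X}\ell_0(\gamma).
\]
The last sum runs over all oriented closed geodesics $\gamma$. We write $\ell(\gamma)$ for the length of $\gamma$ and $\ell_0(\gamma)$ for that of the underlying primitive geodesic.

For prime numbers, the Riemann hypothesis gives an error term $O(X^{1/2+\eps})$. The same bound is expected for $E_Y$, and $E_Y(X)$ is never $o(X^{1/2})$ \cite{Hejhal}. However, $Z$ has about $T^2$ zeros up to height $T$, so that their location yields only
\[
 E_Y(X)=O(X^{3/4}),
\]
see \cite{Huber,Hejhal,Randol}. Anything better requires cancellation among the zeros. For the modular group, Iwaniec \cite{Iwaniec} obtained the exponent $35/48+\eps$. Later work reached $7/10+\eps$ \cite{LS} and $25/36+\eps$ \cite{SY}, and Koyama \cite{Koyama} treated cocompact arithmetic groups. These results depend on Kloosterman sums and $L$-functions. To our knowledge, no exponent below $3/4$ has been established for any non-arithmetic surface.

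M\"oller and Pohl \cite{MP} represented $Z$ as a Fredholm determinant for all cofinite Hecke triangle groups, arithmetic or not. They did so by identifying the traces of powers of a transfer operator with sums over closed geodesics. In these terms, what is missing for the prime geodesic theorem is cancellation in such traces. We obtain it here for closed surfaces, with deformations in Teichm\"uller space taking the place of arithmetic.

\begin{thm}\label{random}
Let $\eps>0$. The Weil--Petersson probability that a closed hyperbolic surface $Y$ of genus $g$ satisfies
\begin{equation}\label{main}
 E_Y(X)=O_Y(X^{1/2+\eps})\qquad\text{as $X\to\infty$}
\end{equation}
tends to $1$ as $g\to\infty$.
\end{thm}

This follows from a result in fixed genus. Write $Y=\Gamma\backslash\D$, with $\D$ the unit disc. We call $Y$ \textit{$L$-tangle-free} if, for each $z\in\D$, the elements of $\Gamma$ which move $z$ by at most $L$ lie in a cyclic subgroup. For instance, this holds if the systole exceeds $L$.

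\begin{thm}\label{fixed}
For all $\eps,\sigma>0$ there exists $L>0$ with the following property. In each genus, Lebesgue-almost every $L$-tangle-free surface $Y$ with systole at least $\sigma$ satisfies \eqref{main}.
\end{thm}

On these surfaces, $\Psi_Y(X+H)-\Psi_Y(X)\sim H$ whenever $X^{1/2+2\eps}\le H\le X$. Every closed surface has a finite cover with systole larger than $L$, and Theorem~\ref{fixed} applies to almost every small deformation of such a cover.

The proof has two parts. Section~\ref{part1} concerns a single surface. Each closed geodesic has a \textit{length gradient}, the differential of its length function on Teichm\"uller space. We show that the gradients of the geodesics of length about $\tau$ are almost all distinct, in the sense of exponential growth rates, already at the coarse resolution $e^{-\tau/k}$. Here $k$ is as large as we wish if $L$ is large. The number of pairs with nearly equal gradients is bounded by the mean square of $\Tr\mc L_\xi^k$, for a randomly twisted transfer operator $\mc L_\xi$. The norm of $\mc L_\xi$ is controlled by the following geometric fact. If the Poincar\'e series of a rational function with poles on $\partial\D$ is very small, then the geodesic rays towards the poles must, up to few choices, travel through $Y$ in pairs.

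In Section~\ref{part2} we average $|\sum_\gamma e^{it\ell(\gamma)}|^2$ over Teichm\"uller space. Only pairs with nearly equal gradients contribute, which gives nearly square-root cancellation for all $t\ge e^{4\tau/k}$. The smaller frequencies are handled by the trace formula. The gain comes from passing from the frequency $t$ to the much smaller frequency $e^{\tau/k}$, at which the transfer operator has small dimension.

The closest earlier result on random surfaces is due to Wu and Xue \cite{WX}. They bound the error term uniformly in the genus, with exponent $3/4+\eps$. Rudnick \cite{Rudnick} studies short intervals on random surfaces. Tsujii \cite{Tsujii} used transversality to bound the error term for expanding semiflows with a generic roof function, where the space of perturbations is infinite-dimensional. Several of our tools are borrowed. Oscillatory operators on the boundary circle are used as in the work of Bourgain and Dyatlov \cite{BD}. The induction on scales is a broad--narrow argument in the manner of Bourgain and Guth \cite{BG}. The passage to non-backtracking products is inspired by \cite{BC,Pisier}, and Lemma~\ref{prony} rests on the annihilating polynomials of Prony's method.

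\section{Preliminaries}\label{prelims}

\subsection{Notation}

We identify closed geodesics with nontrivial conjugacy classes in $\Gamma$, and write $\gamma^+$ for the attracting fixed point of $\gamma$. Hyperbolic distance is denoted by $\dist$. Distances between points of $\partial\D$ are Euclidean, and $|I|$ is the length of an arc $I$. Every $A\in\Aut(\D)$ satisfies
\begin{equation}\label{moebius}
 (Ax-Ay)^2=A'(x)A'(y)(x-y)^2 .
\end{equation}

For an arc $I$ of length $r\le\frac1{10}$ with midpoint $\omega$, we call $\zeta_I=(1-r)\omega$ its \textit{tip}, and we fix $A_I\in\Aut(\D)$ with $A_I0=\zeta_I$. On $I$ we have $|(A_I^{-1})'|\asymp 1/r$ with absolute constants. By \eqref{moebius}, $A_I^{-1}$ multiplies distances within $I$ by a factor $\asymp1/r$.

\subsection{Poincar\'e series}

For a holomorphic function $\varphi$ on $\D$ and $A\in\Aut(\D)$ let $A^*\varphi=(\varphi\circ A)(A')^2$. This action preserves the Euclidean $L^1$-norm and the norm
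\[
 \|\varphi\|=\sup_{z\in\D}\,(1-|z|^2)^2|\varphi(z)|.
\]
The $\Gamma$-invariant $\varphi$ form the finite-dimensional space $Q(Y)$ of holomorphic quadratic differentials. The Poincar\'e series $\Theta\varphi=\sum_{\gamma\in\Gamma}\gamma^*\varphi$ maps integrable holomorphic functions boundedly to $Q(Y)$.

For $p\in\partial\D$ let $e_p(z)=1/(z-p)$. If $Az=(az+b)/(cz+d)$ with $ad-bc=1$, then $A^*e_{Ap}=(cp+d)(cz+d)^{-3}e_p$. Hence
\begin{equation}\label{polerule}
 A^*e_{Ap}\in A'(p)\,e_p+\mc P_A,\qquad
 \mc P_A=\big\{P(z)(cz+d)^{-3}\ \big\vert\ P\in\C[z],\ \deg P\le2\big\}.
\end{equation}
The space $\mc P_A$ is three-dimensional, consists of bounded functions, and does not depend on $p$.

For distinct $x,y\in\partial\D$ we define
\[
 \Phi(x,y)=\Theta(e_xe_y)=\frac{\Theta e_x-\Theta e_y}{x-y}\in Q(Y).
\]
For $|x-x'|\le\delta\le\frac12$, the $L^1$-norm of $e_x-e_{x'}$ is $O(\delta\log(1/\delta))$. Thus $\Phi$ has modulus of continuity $O(\delta\log(1/\delta))$ on each compact set off the diagonal.

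\subsection{Length gradients}

The real cotangent space of Teichm\"uller space at $Y$ is identified with $Q(Y)$ by the pairing $\Rea\int_Y\mu q$ with Beltrami differentials $\mu$. The next lemma is a version of Gardiner's formula \cite{Gardiner}.

\begin{lemma}\label{cocycle}
There is a map $\Xi\colon\Gamma\times\partial\D\to Q(Y)$ such that
\begin{enumerate}[{\rm (i)}]
\item $\Xi(hh',x)=\Xi(h,h'x)+\Xi(h',x)$,
\item $\Xi(h,x)+\Xi(h,y)=2\Phi(hx,hy)-2\Phi(x,y)$ for $x\ne y$,
\item the differential at $Y$ of the length function of $\gamma$ is $-\frac4\pi G(\gamma)$, where $G(\gamma)=-\frac12\Xi(\gamma,\gamma^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be a bounded $\Gamma$-invariant Beltrami coefficient on $\D$, extended by $0$. Let $f_t(z)=z+O(1/z)$ be the quasiconformal map of $\C$ with dilatation $t\mu$. It depends holomorphically on $t$, and its derivative at $t=0$ is $p\mapsto-\frac1\pi\int_\D\mu e_p$, see \cite{Ahlfors}. By unfolding,
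\[
 \frac{d}{dt}\Big\vert_{t=0}\log\big(f_t(x)-f_t(y)\big)=-\frac1\pi\int_Y\mu\,\Phi(x,y).
\]
For $h\in\Gamma$, the map $h_t=f_thf_t^{-1}$ is a Moebius transformation. We define $\Xi$ by
\[
 \frac{d}{dt}\Big\vert_{t=0}\log h_t'(f_t(x))=-\frac1\pi\int_Y\mu\,\Xi(h,x)\qquad\text{for all $\mu$}.
\]
Differentiating \eqref{moebius} for $h_t$ gives (ii) as an identity between functionals of $\mu$. Applied to three distinct points, it shows that $\Xi(h,x)$ does exist in $Q(Y)$. Part (i) is the chain rule.

The complex length of $\gamma_t$ is $-\log\gamma_t'(f_t(\gamma^+))$, which has derivative $-\frac2\pi\int_Y\mu\,G(\gamma)$. The Fuchsian deformation in the direction $\mu$ arises by adding the reflection of $\mu$ in $\partial\D$. This reflection contributes the complex conjugate derivative, which proves (iii).
\end{proof}

\section{Coincidences among length gradients}\label{part1}

This section is devoted to the following theorem. It holds for every surface satisfying the geometric hypotheses, without an exceptional set.

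\begin{thm}\label{pairs}
For each integer $k\ge2$ and each $\sigma>0$ there exists $L>0$ with the following property. Let $Y$ be $L$-tangle-free with systole at least $\sigma$. Then, as $\tau\to\infty$, the number of pairs $(\gamma,\gamma')$ of closed geodesics with
\[
 \ell(\gamma),\ell(\gamma')\in[\tau-2,\tau+2]\qquad\text{and}\qquad
 \|G(\gamma)-G(\gamma')\|\le\tfrac{\tau}{k}\,e^{-\tau/k}
\]
is $O_Y\big(e^{(1+7/k)\tau}\big)$.
\end{thm}

The geometric input is Proposition~\ref{covering}. It is turned into a norm estimate in Proposition~\ref{norm}, from which the theorem follows in Section~\ref{sec_trace}.

\subsection{Locating a pole}

For $q\in\partial\D$ let $v(q)=(\bar q,\bar q^2,\dots,\bar q^m)\in\C^m$. Up to sign, this is the vector of the first $m$ Taylor coefficients of $e_q$ at $0$. We endow $\C^m$ with the maximum norm.

\begin{lemma}\label{prony}
Let $n,n_0\ge1$ and set
\[
 m=n(n_0+1),\qquad M=(2n+1)(n_0+1),\qquad \lambda=2^{-m-2}/m.
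\]
For each subspace $\mc E\subseteq\C^m$ of dimension at most $n_0$ and each $\theta\in(0,1)$, there is a set $\mc Z\subseteq\partial\D$ of fewer than $M$ points with the following property. Suppose that a sum $\sum_ja_jv(q_j)$ of at most $n$ terms, with $a_1\neq0$, lies within $\lambda\theta^m|a_1|$ of $\mc E$. Then at least one of the following holds:
\begin{enumerate}[{\rm (a)}]
\item $q_1$ is at distance less than $2\theta$ from $\mc Z$;
\item there is $j\ne1$ with $|q_j-q_1|<\theta$ and $|a_j|\ge\lambda|a_1|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $q$ good if $q=q_1$ for some sum which satisfies the hypothesis but not (b). Let $\mc Z$ be a maximal set of good points with mutual distances at least $2\theta$. It suffices to show that $\#\mc Z<M$, so suppose the contrary.

For each $q\in\mc Z$ fix such a sum $u_q$, normalized by $a_1=1$, and call the $q_j$ occurring in it its nodes. Draw an arrow from $q$ to another point $\tilde q\in\mc Z$ if some node of $u_q$ is at distance less than $\theta$ from $\tilde q$. At most $n$ arrows leave each point. By Tur\'an's theorem there is a set $\mc Z_0\subseteq\mc Z$ of $n_0+1$ points without arrows between them.

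Any $n_0+1$ vectors in $\mc E$ are linearly dependent. Hence there are coefficients with $|\alpha_q|\le1$ for all $q\in\mc Z_0$, and $\alpha_{q_*}=1$ for some $q_*$, such that $u=\sum_{q\in\mc Z_0}\alpha_qu_q$ has norm at most $(n_0+1)\lambda\theta^m$.

Let $P(w)=w\prod(w-\bar q')$, where $q'$ runs over those nodes of the sums $u_q$, $q\in\mc Z_0$, which satisfy $|q'-q_*|\ge\theta$. There are at most $m-1$ of them. The linear form on $\C^m$ which sends each $v(q)$ to $P(\bar q)$ has norm at most $2^{m-1}$. So its value at $u$ has modulus at most $\theta^m/8$.

On the other hand, this form annihilates all terms of $u$ except $v(q_*)$ and those further terms $a_jv(q_j)$ of $u_{q_*}$ which have $|q_j-q_*|<\theta$. For the latter, $|a_j|<\lambda$ and $|P(\bar q_j)|\le2^m|P(\bar q_*)|$. The value at $u$ thus has modulus at least
\[
 (1-n\lambda2^m)\,|P(\bar q_*)|\ge\tfrac34\theta^m,
\]
a contradiction.
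\end{proof}

\subsection{Small Poincar\'e series}

The next proposition says that the poles of a small Poincar\'e series have only about half of their $n$ degrees of freedom. A \textit{box} is a product of arcs.

\begin{prop}\label{covering}
For all $n\ge2$, $\Lambda\ge1$ and $\sigma>0$ there exists $L>0$ such that the following holds for each $L$-tangle-free $Y$ with systole at least $\sigma$.

Let $I_1,\dots,I_n$ be arcs of lengths $r_i\le\frac1{10}$, let $\mc E\subseteq Q(Y)$ be a complex subspace of dimension at most $2$, and let $0<\beta\le W$. Let $\Omega$ be the set of $p\in I_1\times\dots\times I_n$ for which there are $c_1,\dots,c_n\in\C$ such that
\begin{equation}\label{omega}
 W/\Lambda\le|c_i|r_i\le W\ \text{ for all $i$},\qquad
 \sum_{i=1}^nc_i\,\Theta e_{p_i}\ \text{ lies within $\beta$ of $\mc E$}.
\end{equation}
Then $\Omega$ is covered by $O\big((W/\beta)^{n/2+1}\big)$ boxes with side lengths at most $r_i\beta/W$. The implied constant depends only on $n,\Lambda,\sigma$.
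\end{prop}

\begin{proof}
Take $m,M,\lambda$ from Lemma~\ref{prony} with $n_0=6n+2$. The constants $C_1,C_2,C_3$ below depend only on $n$ and $\Lambda$. We will choose first $\theta$, the reciprocal of an integer, then $D\ge2$ and $C_0\ge1$, and finally $L\ge2D$.

Divide each arc into $1/\theta$ equal arcs, its \textit{children}, and iterate. At stage $t$ the boxes have side lengths $\theta^tr_i$, and \eqref{omega} holds for these lengths with $\theta^tW$ in place of $W$. In Steps 1 and 2 we fix a box of some stage, denote its data again by $I_i,r_i,W$, and assume that $W\ge C_0\beta$. Given a point $p\in\Omega$ in this box, we attach a label to each index $i$. Let $\zeta_i=\zeta_{I_i}$ and $A_i=A_{I_i}$. Call $i$ \textit{thick} if every nontrivial element of $\Gamma$ moves $\zeta_i$ by more than $2D$, and \textit{thin} otherwise.

\smallskip
\textit{Step 1: thick indices.}
Put $q_j=A_j^{-1}p_j$ and $w_j=c_jA_j'(q_j)$. Then $W/C_1\le|w_j|\le C_1W$. By \eqref{polerule}, the differential
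\[
 \sum_jw_j\,\Theta\big((A_j^{-1})^*e_{q_j}\big)
\]
lies within $\beta$ of a subspace of dimension at most $3n+2$, which depends on the box but not on $p$. Fix a thick index $i$ and apply $A_i^*$ to this differential. The result is
\[
 \sum_j\sum_{\gamma\in\Gamma}w_j\,B_{j,\gamma}^*e_{q_j},\qquad B_{j,\gamma}=A_j^{-1}\gamma A_i .
\]
Since $i$ is thick, for each $j$ there is at most one $\gamma$ with $\dist(0,B_{j,\gamma}0)\le D$. If it exists, we call $j$ \textit{near} and write $B_j=B_{j,\gamma}$. Note that $B_i$ is the identity.

Let $U$ be the hyperbolic ball of radius $1$ about $0$. For fixed $j$ and the remaining $\gamma$, the balls $B_{j,\gamma}U$ are disjoint and have distance at least $D-1$ from $0$. Summing over these $\gamma$, we get
\[
 \sum_\gamma\int_U|B_{j,\gamma}^*e_{q_j}|\le\int_{\dist(0,z)\ge D-1}|e_{q_j}|\ll e^{-D/2}.
\]
For near $j$ let $q_j'=B_j^{-1}q_j$ and $a_j=w_jB_j'(q_j')$. We apply \eqref{polerule} to each $B_j$ and take the first $m$ Taylor coefficients at $0$. This shows that
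\[
 \sum_{j\text{ near}}a_jv(q_j')
\]
lies within $C_2(We^{-D/2}+\beta)$ of a subspace of $\C^m$ of dimension at most $6n+2$. This subspace again does not depend on $p$. As $|a_i|\ge W/C_1$, we may choose $D$ and $C_0$, depending on $\theta$, such that this distance is at most $\lambda\theta^m|a_i|$. Now Lemma~\ref{prony} applies, with $q_i'=q_i$ as the distinguished node.

In case (a) we label $i$ as \textit{listed}. Then $p_i$ lies in one of at most $C_3$ children of $I_i$, which are determined by the box.

In case (b) we label $i$ as \textit{tied to $j$}, for an index $j\ne i$ as in (b). Then
\[
 |B_j^{-1}q_j-q_i|<\theta\qquad\text{and}\qquad|(B_j^{-1})'(q_j)|\le C_1^2/\lambda.
\]
Consider two points of $\Omega$ in the box which carry this label and have their $j$-th coordinates in the same child. Their values of $q_j$ differ by $O(\theta)$. By \eqref{moebius} and the derivative bound, their values of $B_j^{-1}q_j$ differ by $O(\theta C_1^2/\lambda)$, and hence so do their values of $q_i$. So the child containing $p_j$ determines the child containing $p_i$ up to $C_3$ choices.

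\smallskip
\textit{Step 2: thin indices.}
If $i$ is thin, the nontrivial elements which move $\zeta_i$ by at most $2D$ have a common axis $\mathfrak a$, because $L\ge2D$. Its distance $\varrho$ from $\zeta_i$ satisfies $\cosh\varrho\le\sinh D/\sinh(\sigma/2)$. Consequently $\zeta_i$, and hence $p_i$, is within Euclidean distance $Kr_i$ of an endpoint of $\mathfrak a$, where $K=K(D,\sigma)$.

If $p_i$ is even within $\theta r_i$ of an endpoint of $\mathfrak a$, we label $i$ as \textit{listed}. Again this leaves at most $C_3$ children, determined by the box. Otherwise we label $i$ as \textit{exceptional}.

\smallskip
\textit{Step 3: exceptional labels are rare.}
Fix $p$ and $i$, and follow the stages. Suppose that $i$ is exceptional at stage $t$ and thin, with the same axis, at a stage $t'>t$. Then $K\theta^{t'-t}>\theta$, so $t'-t<t_0$ for some integer $t_0=t_0(K,\theta)\ge 1$.

Consecutive tips are at distance $\log(1/\theta)+O(1)$. Choose $L$ so large that any two tips at most $2nt_0$ stages apart have distance at most $L/2-D$. If $i$ is thin at two such stages, then the two group elements in question both move the first tip by at most $L$. So they have the same axis. Therefore, among any $2nt_0$ consecutive stages, $i$ is exceptional at most $t_0$ times. The total number of exceptional labels of $p$ in the first $t$ stages, counted over all $i$, is thus at most $t/2+nt_0$.

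\smallskip
\textit{Step 4: counting.}
Fix a box and one of the at most $(n+2)^n$ labellings, with $b$ exceptional indices. No index is tied to itself, so the relation ``tied to'' has at most $n/2$ cycles. Choose the children freely for the exceptional indices and for one index in each cycle. The children for all other indices are then determined successively, each up to $C_3$ choices. Hence at most $C_3^n\theta^{-n/2-b}$ boxes of the next stage contain a point of $\Omega$ with this labelling. We now fix $\theta$ such that $(n+2)^nC_3^n\le\theta^{-1/2}$.

Return to the original $r_i$ and $W$, and let $t\ge0$ be minimal with $\theta^tW<C_0\beta$. Summing over all sequences of labellings and using Step 3, we find that $\Omega$ meets at most
\[
 \theta^{-t/2}\,\theta^{-nt/2}\,\theta^{-t/2-nt_0}\ll(W/\beta)^{n/2+1}
\]
boxes of stage $t$. Their side lengths are less than $C_0r_i\beta/W$, and a bounded further subdivision finishes the proof.
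\end{proof}

\subsection{An oscillatory operator on the boundary}

To apply Proposition~\ref{covering} we need poles with residues of comparable size. The following lemma will allow us to arrange this.

\begin{lemma}\label{nonback}
Let $H$ be a linear map between finite-dimensional Hilbert spaces. Let $(P_i)$ and $(Q_j)$ be orthogonal projections on the target and the source, respectively, each family summing to the identity. Set $\kappa=\max_{i,j}\{\|P_iH\|,\|HQ_j\|\}$ and
\[
 V_j=\sum_{i\ne i'}P_iHQ_jH^*P_{i'},\qquad
 \mc N=\sum_{j_1\ne j_2,\ \dots,\ j_{k-1}\ne j_k}V_{j_1}\cdots V_{j_k}.
\]
Then $\|H\|\le C_k\big(\kappa+\|\mc N\|^{1/2k}\big)$, where $C_k\ge1$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $\alpha=\|H\|\ge\kappa$ and $S_l=\sum_jV_j^l$. Since $S_1=HH^*-\sum_iP_iHH^*P_i$, we have $\alpha^2-\kappa^2\le\|S_1\|\le\alpha^2$.

Write $V_j=U_j-U_j'$ with $U_j=HQ_jH^*$ and $U_j'=\sum_iP_iU_jP_i$. Both $U_j$ and $U_j'$ lie between $0$ and $\kappa^2$, and both $\sum_j U_j$ and $\sum_j U_j'$ are at most $\alpha^2$. Hence $\|V_j\|\le\kappa^2$ and $V_j^2\le2\kappa^2(U_j+U_j')$. It follows that $\|S_l\|\le4\kappa^2\alpha^{2l-2}$ for $l\ge2$.

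By inclusion--exclusion,
\[
 \mc N=\sum_{l_1+\dots+l_r=k}(-1)^{k-r}S_{l_1}\cdots S_{l_r},
\]
where the sum is over all compositions of $k$. As $S_1$ is self-adjoint, we obtain
\[
 \|\mc N\|\ge(\alpha^2-\kappa^2)^k-8^k\kappa^2\alpha^{2k-2}.
\]
This is at least $\alpha^{2k}/2$ as soon as $\alpha/\kappa$ is large in terms of $k$.
\end{proof}

Fix a real inner product $\langle\cdot,\cdot\rangle$ on $Q(Y)$, with norm $|\cdot|$. Let $\xi$ be a standard Gaussian vector in this space, so that
\begin{equation}\label{gauss}
 \E\,e^{iR\langle\xi,q\rangle}=e^{-R^2|q|^2/2}>0\qquad\text{for all $q\in Q(Y)$}.
\end{equation}

\begin{prop}\label{norm}
For each $k\ge2$ and $\sigma>0$ there exists $L>0$ such that the following holds for each $L$-tangle-free $Y$ with systole at least $\sigma$.

Let $I_0,J_0$ be arcs of length $r_0\le\frac1{10}$ at distance $d_0\ge2r_0$, and let $R\ge r_0^{-2}$. Let $\nu_1$ on $I_0$ and $\nu_2$ on $J_0$ be finitely supported measures such that $\nu_i(I)\le K\max\{|I|,1/R\}$ for all arcs $I$. Then the operator
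\[
 \mc B\colon L^2(\nu_2)\to L^2(\nu_1),\qquad
 \mc Bf(x)=\int e^{iR\langle\xi,\Phi(x,y)\rangle}f(y)\,d\nu_2(y),
\]
satisfies $\E\|\mc B\|^{2k}\ll R^{4-k}$. The implied constant does not depend on $R$, $\nu_1$ or $\nu_2$, once $K$ is fixed.
\end{prop}

\begin{proof}
Fix an integer $N\ge(8C_k)^{2k}$, and take $L$ from Proposition~\ref{covering} with $n=4k-2$ and $\Lambda=8N$. Subdivide $I_0$ and $J_0$ repeatedly into $N$ equal children. For arcs $I\subseteq I_0$ and $J\subseteq J_0$ arising in this way, let $\mc B_{I,J}=1_I\mc B1_J$.

Suppose that $|I||J|\ge1/R$. Number the children of $I$ and of $J$ consecutively, and split $\mc B_{I,J}$ into four operators according to the parities of the children. Let $H$ be one of them. We apply Lemma~\ref{nonback} to $H$ and the projections onto the children, and we first estimate the resulting operator $\mc N$.

Its kernel $\mc N(x_0,x_k)$ is the integral of
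\[
 \exp\Big(iR\Big\langle\xi,\sum_{l=1}^k\big(\Phi(x_{l-1},y_l)-\Phi(x_l,y_l)\big)\Big\rangle\Big)
\]
over $y_1,x_1,\dots,x_{k-1},y_k$. The domain of integration is such that consecutive $x$'s lie in different children of equal parity, and likewise consecutive $y$'s.

Expand $|\mc N(x_0,x_k)|^2$, and list the points of the two paths cyclically as $p_0,\dots,p_{4k-1}$, with $p_0=x_0$ and $p_{2k}=x_k$. By \eqref{gauss}, $\E|\mc N(x_0,x_k)|^2$ is the integral of $\exp(-R^2|\Theta\varphi|^2/2)$ over the other $n$ points, where
\[
 \varphi=\sum_j(-1)^je_{p_j}e_{p_{j+1}}=\sum_jc_je_{p_j},\qquad
 c_j=\frac{(-1)^j(p_{j+1}-p_{j-1})}{(p_j-p_{j+1})(p_j-p_{j-1})}.
\]
All distances $|p_j-p_{j\pm1}|$ lie in $[d_0,2d_0]$. For $j\ne0,2k$, the points $p_{j-1}$ and $p_{j+1}$ are separated by at least one child. Hence the first condition in \eqref{omega} holds for these $j$, with $W=|I||J|/d_0^2$ and with $r_j=|I|$ for even $j$, $r_j=|J|$ for odd $j$.

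Let $\beta=(\log R)/R$, and let $\mc E$ be spanned by $\Theta e_{x_0}$ and $\Theta e_{x_k}$. The region where $\|\Theta\varphi\|>\beta$ contributes $O(R^{-2k})$ to the integral. If $\beta\le W$, Proposition~\ref{covering} covers the remaining region by boxes whose side lengths we may take to be $r_j\beta/W\gg1/R$. So this region has measure
\[
 \ll|I|^{2k-2}|J|^{2k}(\beta/W)^{n/2-1}\ll\beta^{2k-2}.
\]
If $\beta>W$, the same bound holds for the whole domain. Bounding the operator norm by the Hilbert--Schmidt norm, we obtain $\E\|\mc N\|^2\ll R^{3-2k}$, and thus $\E\|\mc N\|\ll R^{3/2-k}$.

There are $O(R\log R)$ pairs $(I,J)$ with $|I||J|\ge1/R$. Let $b$ be the maximum of $\|\mc N\|^{1/2k}$ over all these pairs and the four parities. Then $\E\,b^{2k}\ll R^{3-k}$.

Let $M_l$ be the maximum of $\|\mc B_{I,J}\|$ over the pairs with $|I||J|=r_0^2N^{-l}$. As long as $r_0^2N^{-l}\ge1/R$, Lemma~\ref{nonback} gives
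\[
 M_l\le4C_k(M_{l+1}+b).
\]
For the first $l$ with $r_0^2N^{-l}<1/R$, both arcs have length $\gg1/R$, and the Hilbert--Schmidt bound gives $M_l\ll R^{-1/2}$. This $l$ is at most $1+\log R/\log N$. By the choice of $N$,
\[
 \|\mc B\|=M_0\ll R^{1/2k}\big(R^{-1/2}+b\big).
\]
Taking the $2k$-th moment proves the claim.
\end{proof}

\subsection{The twisted transfer operator}\label{sec_trace}

\begin{proof}[Proof of Theorem~\ref{pairs}]
Take $L$ from Proposition~\ref{norm}. Constants may now depend on $Y$ and $k$. Let $\Delta$ be the diameter of $Y$, and set $\rho=\tau/k$ and $R=e^\rho/\rho$. Let
\[
 S=\big\{h\in\Gamma\ \big\vert\ |\dist(0,h0)-\rho|\le2\Delta+1\big\}.
\]
For $h\in S$ put $x(h)=h0/|h0|$ and $y(h)=x(h^{-1})$. Then $h$ maps $y(h)$ to $-x(h)$. By a packing argument, an arc $I$ contains $x(h)$ for only $O(e^\rho|I|+1)$ elements $h\in S$, and the same holds for $y(h)$. In particular $\#S\ll e^\rho$.

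We first cut each geodesic into $k$ pieces. Let $|\ell(\gamma)-\tau|\le2$. After a conjugation, the axis of $\gamma$ contains a point $z_0$ with $\dist(0,z_0)\le\Delta$. Let $z_0,z_1,\dots,z_k=\gamma z_0$ be equally spaced points on the axis. Choose $u_j\in\Gamma$ with $\dist(u_j0,z_j)\le\Delta$, such that $u_0=1$ and $u_k=\gamma$. Then
\[
 \gamma=h_1\cdots h_k\qquad\text{with}\quad h_j=u_{j-1}^{-1}u_j\in S.
\]
Put $p_j=u_j^{-1}\gamma^+$, so that $p_{j-1}=h_jp_j$. From now on, indices are read modulo $k$.

The image of the axis under $u_j^{-1}$ passes within $\Delta$ of $0$. Its forward endpoint $p_j$ is within $O(e^{-\rho})$ of $x(h_{j+1})$, and its backward endpoint is within $O(e^{-\rho})$ of $y(h_j)$. For large $\tau$ we therefore have
\begin{equation}\label{separated}
 |x(h_{j+1})-y(h_j)|\ge c_0
\end{equation}
with a constant $c_0>0$ depending only on $\Delta$. Lemma~\ref{cocycle} yields
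\begin{align*}
 G(\gamma)&=-\tfrac12\sum_j\Xi(h_j,p_j)\\
 &=\sum_j\Big(\tfrac12\Xi\big(h_j,y(h_j)\big)-\Phi\big(p_{j-1},-x(h_j)\big)+\Phi\big(p_j,y(h_j)\big)\Big).
\end{align*}
Set $a(h)=\frac12\Xi(h,y(h))-\Phi(x(h),-x(h))$. The modulus of continuity of $\Phi$ gives
\begin{equation}\label{birkhoff}
\begin{aligned}
 G(\gamma)&=F(h_1,\dots,h_k)+O(1/R),\\
 F(h_1,\dots,h_k)&=\sum_j\Big(a(h_j)+\Phi\big(x(h_{j+1}),y(h_j)\big)\Big).
\end{aligned}
\end{equation}

Partition $\partial\D$ into equal arcs of a fixed length $r_0\le\frac1{10}\min\{1,c_0\}$. Let $\chi(x,y)=1$ if the arcs containing $x$ and $y$ have distance at least $c_0/2$, and $\chi(x,y)=0$ otherwise. We define the transfer operator $\mc L_\xi$ on $\ell^2(S)$ by
\[
 \mc L_\xi f(h)=\sum_{h'\in S}\chi\big(x(h'),y(h)\big)\,
 e^{iR\langle\xi,\,a(h)+\Phi(x(h'),y(h))\rangle}f(h'),
\]
where terms with $\chi=0$ are omitted. Then $\Tr\mc L_\xi^k$ is the sum of $e^{iR\langle\xi,F(\mathbf h)\rangle}$ over the tuples $\mathbf h\in S^k$ for which $\chi(x(h_{j+1}),y(h_j))=1$ for all $j$. By \eqref{gauss},
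\[
 \E\,\big|\Tr\mc L_\xi^k\big|^2=\sum_{\mathbf h,\mathbf h'}e^{-R^2|F(\mathbf h)-F(\mathbf h')|^2/2}.
\]
All terms are positive. By \eqref{separated}, the tuple attached to each $\gamma$ occurs in the sum, and distinct geodesics have distinct tuples. By \eqref{birkhoff}, each pair $(\gamma,\gamma')$ counted in the theorem contributes $\gg1$.

It remains to bound the left-hand side. The factor $e^{iR\langle\xi,a(h)\rangle}$ does not affect the norm of $\mc L_\xi$. Splitting according to the pairs of arcs, we see that $\|\mc L_\xi\|$ is at most $e^\rho$ times a sum of boundedly many norms $\|\mc B\|$ as in Proposition~\ref{norm}. The measures are the restrictions of $e^{-\rho}\sum_h\delta_{x(h)}$ and $e^{-\rho}\sum_h\delta_{y(h)}$ to these arcs. Therefore
\[
 \E\,\big|\Tr\mc L_\xi^k\big|^2\le(\#S)^2\,\E\|\mc L_\xi\|^{2k}
 \ll e^{(2k+2)\rho}R^{4-k}\ll e^{(k+7)\rho}.\qedhere
\]
\end{proof}

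\section{The prime geodesic theorem}\label{part2}

We now let the surface vary. Fix $k\ge10$ and $\sigma>0$, and take $L$ from Theorem~\ref{pairs}. We will prove that almost every $L$-tangle-free surface with systole at least $\sigma$ satisfies
\begin{equation}\label{goal}
 E_Y(X)=O_Y(X^{1/2+5/k}).
\end{equation}

\subsection{Averaging over Teichm\"uller space}

Identify Teichm\"uller space with $\R^d$, $d=6g-6$, by real-analytic coordinates, and let $\ell_\gamma$ be the length function of $\gamma$. On each compact set we have
\begin{equation}\label{derivs}
 |\partial^\alpha\ell_\gamma|\ll_\alpha\ell_\gamma\qquad\text{uniformly in $\gamma$}.
\end{equation}
Indeed, $\ell_\gamma$ extends to a holomorphic function with positive real part on quasi-Fuchsian space, namely the complex length. So \eqref{derivs} follows from the inequalities of Harnack and Cauchy. Also, uniformly on compact sets, there are $O(e^\tau)$ closed geodesics of length at most $\tau$.

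Fix a smooth function $w$ supported in $(-1,1)$ with $w=1$ on $[-\frac34,\frac34]$. For integers $\tau\ge2$ define
\[
 \mc D_\tau(t;Y)=\sum_\gamma\ell_0(\gamma)\,w\big(\ell(\gamma)-\tau\big)\,e^{-it\ell(\gamma)},
\]
where the lengths are those on $Y$.

\begin{prop}\label{ae}
Almost every $L$-tangle-free surface $Y$ with systole at least $\sigma$ satisfies
\begin{equation}\label{aebound}
 \int_{e^{4\tau/k}\le|t|\le e^\tau}|\mc D_\tau(t;Y)|\,\frac{dt}{|t|}\ll_Ye^{(1/2+5/k)\tau}
 \qquad\text{for all integers $\tau\ge2$}.
\end{equation}
\end{prop}

\begin{proof}
Call a pair $(\gamma,\gamma')$ \textit{close} at $Y$ if both lengths lie in $[\tau-2,\tau+2]$ and $|\nabla\ell_\gamma-\nabla\ell_{\gamma'}|\le e^{-\tau/k}$ at $Y$. Let $\mc G_K$ be the Borel set of points in the ball of radius $K$ in $\R^d$ at which, for every $\tau$, there are at most $Ke^{(1+7/k)\tau}$ close pairs. By Lemma~\ref{cocycle}(iii) and Theorem~\ref{pairs}, each surface under consideration lies in $\mc G_K$ for some integer $K$. So it suffices to prove \eqref{aebound} almost everywhere on $\mc G_K$.

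Let $\tau$ be large, $|t|\ge e^{4\tau/k}$, $r=e^{-2\tau/k}$ and $Y_0\in\mc G_K$. Let $\psi\ge0$ be a fixed smooth function of compact support on $\R^d$ which equals $1$ on the unit ball. We expand the square in
\[
 \int_{\R^d}\psi(u)\,|\mc D_\tau(t;Y_0+ru)|^2\,du .
\]
By \eqref{derivs}, only geodesics whose length at $Y_0$ lies in $[\tau-2,\tau+2]$ occur. For each pair $(\gamma,\gamma')$ the amplitude and each of its $u$-derivatives is $O(\tau^2)$. So the pairs which are close at $Y_0$ contribute $O(\tau^2e^{(1+7/k)\tau})$.

For any other pair, let $\kappa>e^{-\tau/k}$ be the norm of $\nabla\ell_\gamma-\nabla\ell_{\gamma'}$ at $Y_0$. Write the phase as $tr\kappa\,\phi(u)$, where
\[
 \phi(u)=(r\kappa)^{-1}(\ell_{\gamma'}-\ell_\gamma)(Y_0+ru).
\]
Then $|\nabla\phi(0)|=1$. By \eqref{derivs}, each derivative of $\phi$ of order at least $2$ is $O(\tau r/\kappa)=o(1)$. Moreover $|t|r\kappa\ge e^{\tau/k}$. Integrating by parts $2k$ times, we see that the pair contributes $O(\tau^2e^{-2\tau})$. There are $O(e^{2\tau})$ pairs in total.

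The set $\mc G_K$ is covered by $O(r^{-d})$ balls of radius $r$ with centers in $\mc G_K$. Consequently
\[
 \int_{\mc G_K}|\mc D_\tau(t;Y)|^2\,dY\ll e^{(1+8/k)\tau}\qquad\text{uniformly for $|t|\ge e^{4\tau/k}$}.
\]
By Minkowski's inequality, the left-hand side of \eqref{aebound} has norm $O(\tau e^{(1/2+4/k)\tau})$ in $L^2(\mc G_K)$. Chebyshev's inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

\subsection{Low frequencies and the trace formula}

\begin{prop}\label{deduce}
If $Y$ satisfies \eqref{aebound}, then it satisfies \eqref{goal}.
\end{prop}

\begin{proof}
We use the conventions $\wh f(t)=\int f(v)e^{-itv}\,dv$ and $f_T(v)=Tf(Tv)$. Choose even smooth functions $\eta$ and $\phi$, supported in $[-1,1]$ and with integral $1$, such that $\eta\ge0$ and $\wh\phi(t)=1+O(|t|^k)$ near $0$. Let $\tau$ be a large integer, and set
\[
 T_0=e^{5\tau/k},\qquad T_1=e^{\tau/2},\qquad F=\Psi_Y(e^{\,\cdot})*\eta_{T_1}.
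\]
We estimate $F(u)$ for $|u-\tau|\le\frac35$.

First consider $F-F*\phi_{T_0}$. Its value at $u$ is $\sum_\gamma\ell_0(\gamma)\,\omega(u-\ell(\gamma))$, where $\omega$ is supported in $[-\frac1{10},\frac1{10}]$ and
\[
 \wh\omega(t)=\frac{\wh\eta(t/T_1)\big(1-\wh\phi(t/T_0)\big)}{it}.
\]
We may insert the factor $w(\ell(\gamma)-\tau)$ into this sum. Hence
\[
 F(u)-F*\phi_{T_0}(u)=\frac1{2\pi}\int_\R\wh\omega(t)\,e^{itu}\,\mc D_\tau(t;Y)\,dt .
\]
For $|t|\le e^{4\tau/k}$ and for $|t|\ge e^\tau$ we use the trivial bound $\mc D_\tau\ll\tau e^\tau$. These ranges contribute $O(\tau)$, by the vanishing of $1-\wh\phi$ at $0$ and the decay of $\wh\eta$, respectively. By \eqref{aebound}, the remaining range contributes $O(e^{(1/2+5/k)\tau})$.

To evaluate $F*\phi_{T_0}(u)$ we proceed as in \cite{Randol}. Let
\[
 f=1_{[-u,u]}*\eta_{T_1}*\phi_{T_0},\qquad h(r)=\wh f(r+\tfrac i2)+\wh f(r-\tfrac i2).
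\]
Thus $h$ is the Fourier transform of $2\cosh(v/2)f(v)$. Write the Laplace eigenvalues as $\frac14+r_j^2$. The Selberg trace formula \cite{Hejhal} reads
\[
 \sum_jh(r_j)=(g-1)\int_\R h(r)\,r\tanh(\pi r)\,dr
 +\sum_\gamma\ell_0(\gamma)\coth\big(\tfrac12\ell(\gamma)\big)f\big(\ell(\gamma)\big).
\]
The last sum equals $F*\phi_{T_0}(u)+O(\tau^2)$. We have
\[
 \wh f(z)=\frac{2\sin(uz)}{z}\,\wh\eta(z/T_1)\,\wh\phi(z/T_0),
\]
and so, for real $r$,
\[
 h(r)\ll e^{\tau/2}(1+|r|)^{-1}(1+|r|/T_0)^{-2}.
\]
By Weyl's law, the real $r_j$ and the integral together contribute $O(e^{\tau/2}T_0)$. The remaining terms have $r_j=i(s_j-\frac12)$ with $s_j>\frac12$. For these, $h(r_j)=e^{s_ju}/s_j+O(e^{\tau/2})$. Altogether,
\[
 F(u)=\sum_{s_j>1/2}\frac{e^{s_ju}}{s_j}+O\big(e^{(1/2+5/k)\tau}\big).
\]

Finally, $\Psi_Y$ is non-decreasing and $\eta\ge0$, so
\[
 F(u-1/T_1)\le\Psi_Y(e^u)\le F(u+1/T_1).
\]
Shifting $u$ by $1/T_1$ changes the main term by $O(e^{\tau/2})$. Taking $u=\log X$ and $\tau$ a nearest integer proves \eqref{goal}.
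\end{proof}

\begin{proof}[Proof of Theorems~\ref{fixed} and \ref{random}]
Theorem~\ref{fixed} follows from Propositions~\ref{ae} and \ref{deduce} with $k\ge\max\{10,5/\eps\}$.

For Theorem~\ref{random} we use two facts on Weil--Petersson random surfaces. By Mirzakhani \cite[Theorem~4.2]{Mirzakhani}, the probability that the systole is less than $\sigma$ is $O(\sigma^2)$ for small $\sigma$, uniformly in the genus. By Monk and Thomas \cite{MT}, for each fixed $L$ the probability of being $L$-tangle-free tends to $1$. (They define tangle-freeness in terms of embedded subsurfaces and deduce the property used here, with a proportional value of $L$.) The Weil--Petersson measure lies in the Lebesgue class. By Theorem~\ref{fixed}, the probability that \eqref{main} fails therefore has limit superior $O(\sigma^2)$ as $g\to\infty$. Letting $\sigma\to0$ finishes the proof.
\end{proof}

\subsection{Comparison with the expected bound in fixed genus}

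Our argument does not identify a single surface for which \eqref{main} holds. It also says nothing about rigid groups such as the Hecke triangle groups of \cite{MP}, nor about surfaces with cusps. Moreover, the dependence of $L$ on $\eps$ is inherent in the method. The gradients of the geodesics of length about $\tau$ lie in a ball of radius $O(\tau)$ in $\R^{6g-6}$. So, by the pigeonhole principle, the conclusion of Theorem~\ref{pairs} can hold only if $k\le6g+1$. The following case of the expected bound thus remains open.

\begin{conj}
For each $g\ge2$, almost every closed hyperbolic surface of genus $g$ satisfies \eqref{main} for every $\eps>0$.
\end{conj}

\end{document}
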